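# Only finitely many Shimura curves have torsion Ceresa cycle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Qiu's conjecture that only finitely many Shimura curves have torsion modified diagonal cycle, or equivalently torsion Ceresa cycle. The totally real field, the quaternion algebra and the congruence level are all arbitrary. For maximal arithmetic groups we prove more: the Beilinson–Bloch height of the cycle grows at least linearly with the genus.

## 1. Introduction

Let $X$ be a smooth projective complex curve of genus $g$, and let $e$ be a $\mathbb Q$-divisor of degree one. For $\emptyset\ne I\subset\{1,2,3\}$, let $\Delta_I$ be the diagonal in the coordinates of $I$, times $e$ in each other coordinate. The Gross–Schoen cycle is
$$\Delta_e=\sum_I(-1)^{3-|I|}\Delta_I\in \mathrm{CH}^2(X^3)_{\mathbb Q}.$$
Call $X$ *critical* if $\Delta_e=0$ for some $e$. For $g\ge2$ this forces $e=\xi:=K_X/(2g-2)$, and it is equivalent to the Ceresa cycle being torsion modulo rational equivalence [Z10, Thm. 1.5.5]. Hyperelliptic curves are critical, and so are some non-hyperelliptic Shimura curves.

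A *congruence group* is an arithmetic lattice $\Gamma\subset\mathrm{PSL}_2(\mathbb R)$ containing a principal congruence subgroup of the norm-one group of a quaternion order. Its *Shimura curve* $X_\Gamma$ is the compactification of $\Gamma\backslash\mathbb H$. Qiu [Q] conjectured that only finitely many Shimura curves are critical.

**Previous results.**

- Qiu proved finiteness for hyperelliptic Shimura curves. He also proved that the curves satisfying a representation-theoretic sufficient condition for criticality ("auto-critical" curves) come from finitely many quaternion algebras.
- Kerr, Li, Qiu and Yang [KLQY] proved non-criticality for $\Gamma_1(2N)\cap\Gamma(2)$ with $N$ large.
- Lupoian and Rawson [LR] proved that only finitely many $X_0(N)$ are critical, and that $X_0(p)$ has nonzero Ceresa cycle exactly when it is not hyperelliptic.
- The recent preprints [P1] and [P2] study, respectively, $X_0^+(p)$ and non-vanishing through semistable reduction.

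To my knowledge the conjecture was open even for congruence subgroups of $\mathrm{SL}_2(\mathbb Z)$.

**Theorem A.** *Up to conjugacy, only finitely many congruence groups $\Gamma\subset\mathrm{PSL}_2(\mathbb R)$ have $X_\Gamma$ critical.*

This also proves the finiteness of auto-critical curves, a second conjecture in [Q]. Qiu further asks that these finite sets be computable. Our proof is ineffective and does not address that.

Let $F$ be totally real, of degree $n$ and discriminant $d$. Let $B/F$ be a quaternion algebra of discriminant $\mathfrak D$, split at exactly one real place, and let $O$ be an Eichler order of squarefree level $\mathfrak N$. Let $\Gamma_O\subset\mathrm{PSL}_2(\mathbb R)$ be the normalizer of $O$, and $X_O$ its curve. Every arithmetic lattice lies in some $\Gamma_O$ [Bo]. Put $N=\mathrm N(\mathfrak{DN})$ and $Q=dN$.

**Theorem B.** *As $Q\to\infty$, uniformly in $F$, $B$ and $O$, the genus $g$ of $X_O$ tends to infinity and the absolute Beilinson–Bloch height satisfies*
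$$\langle\Delta_\xi,\Delta_\xi\rangle\ \ge\ \Big(\frac12-o(1)\Big)\,g\,\frac{\log Q}{n}.$$

**Method.** The starting point is the method of Banerjee and Chaudhuri [BC] for $X_0(p^2)$, which builds on Abbes–Ullmo and Michel–Ullmo. They compute $\bar\omega^2$ on an explicit semistable model, using the fact that the canonical class is carried by cusps and elliptic points of controlled height. They then pass to Zhang's admissible pairing by bounding resistances on the reduction graph.

We carry this out for all $X_O$ and insert the result into Zhang's formula for $\langle\Delta_\xi,\Delta_\xi\rangle$. Yuan's modular height formula replaces the computation at the cusps. The main work is to make the estimates uniform in $n$ (§§3–8). Deep level is handled in §9 by a separate argument with Hecke correspondences.

## 2. Notation and quoted results

Write $q=q_v$ for the norm of a finite place $v$ of $F$, and $S$ for the set of $v\mid\mathfrak{DN}$. Let $G=B^\times/F^\times$. Let $K\subset G(\mathbb A_f)$ be the normalizer of $\widehat O$, and $K^0\subset K$ the image of $\widehat O^\times$.

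The curve $X_O$ is a geometric component of the Shimura curve $X_K/F$. These components are Galois conjugate. Every conjugate of $X_O$ over $\mathbb Q$ is some $X_{O'}$ with the same $n$ and $Q$ [YZZ, §3.1]. Bounded $Q$ allows only finitely many conjugacy classes of $\Gamma_O$, and the area of $X_O$ tends to infinity with $Q$ [Bo].

In §§2–8, implied constants and the letter $c>0$ are absolute unless indicated otherwise. Minkowski's bound gives $n\ll\log 3Q$.

Heights and intersection numbers are normalized by the degree of the field of definition, and $\sum_w$ is the correspondingly weighted sum over places. The archimedean places have total weight $1$. Above $v$, we give a uniformizer of $F_v$ valuation $1$. The places above $v$ then contribute $(\log q)/n$ times an average over the components of $X_K\otimes\overline F_v$.

**Critical curves.** If $f:X\to X'$ is nonconstant, then $f_*\Delta_e=(\deg f)\Delta_{f_*e}$. So a curve covered by a critical curve is critical.

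For a correspondence $Z$ on $X$, let $\mathrm{Fix}(Z)$ be its intersection with the diagonal. If $\Delta_\xi=0$, intersecting with $Z\times X$ and projecting to the last factor gives the Chow–Heegner relation [DRS, KLQY]
$$\mathrm{Fix}(Z)=Z\xi+Z^t\xi-c(Z)\,\xi\quad\text{in }\mathrm{Pic}(X)_{\mathbb Q},\qquad c(Z)=\mathrm{tr}(Z\mid H^1(X))\in\mathbb Z.\tag{2.1}$$

**Zhang's formulas** [Z93, Z10]. Let $\bar\omega$ be the dualizing sheaf of the stable model with the Arakelov metrics. Then
$$\omega_a^2=\bar\omega^2-\sum_{w\nmid\infty}\varepsilon_w\ge0,\qquad \langle\Delta_\xi,\Delta_\xi\rangle=\frac{2g+1}{2g-2}\,\omega_a^2-\sum_w\varphi_w .\tag{2.2}$$
A critical curve over $\overline{\mathbb Q}$ has height zero.

At a finite place, let the stable reduction graph have total length $\ell$, canonical divisor $\mu_\omega$, resistance function $r$ and tau constant $\tau$. Put $\Theta=\sum_{x,y}\mu_\omega(x)\mu_\omega(y)r(x,y)$. By Cinkir [Ci],
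$$\varepsilon=\frac{4g-4}{g}\tau+\frac{\Theta}{2g},\qquad \varphi=\frac{5g-2}{g}\tau+\frac\Theta{4g}-\frac\ell4 .$$
Since $\tau\le\ell/4$ [BR], we get
$$\varepsilon+\varphi\le2\ell+\frac{3\Theta}{4g}.\tag{2.3}$$

**Discriminants.** Put $b(q)=4\log q\sum_{m=1}^3(q^m+1)^{-1}$. Since $\log(4\pi e^{1+\gamma_0})>4.1$, where $\gamma_0$ is Euler's constant, the unconditional Odlyzko–Poitou bound with prime terms [Po] gives, for each fixed $y$,
$$\log d\ge4.1\,n+\sum_{q_v\le y}b(q_v)-O_y(1).\tag{2.4}$$
By Zimmert [Zi], every ideal class of $F$ contains an integral ideal of norm $\ll7^{-n}\sqrt d$. (His asymptotic constant is $\sqrt{50.7}$.) Hence, for $0<\kappa<1$,
$$h_F\ll7^{-n}d^{(1+\kappa)/2}\zeta_F(1+\kappa).\tag{2.5}$$

**Hyperbolic geometry.** Congruence quotients have $\lambda_1\ge3/16$ (Selberg, Gelbart–Jacquet, Jacquet–Langlands). Hence their gonality is $\gg$ their area [Ab].

By [FHR, Thms. A and D], the $R$-thin part of $X_O$ has relative area $o(1)$ for fixed $R$, and relative area at most $e^{-cn}$ for $R\le cn$. So for fixed $R$ and $A$, as $Q\to\infty$,
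$$n^A\big(1+\mathrm{area}(R\text{-thin part})\big)=o(\mathrm{area}\,X_O).\tag{2.6}$$
The term $1$ is allowed because the thick part contains an embedded ball of radius $\gg n$ when $n$ is large.

## 3. Torsion is rare

In this section $B$ may also be totally definite. In that case let $\Omega=G(F)\backslash G(\mathbb A_f)/K$, with $\mathrm{vol}\,\Omega=\sum_P|\mathrm{Stab}\,P|^{-1}$. Otherwise let $\Omega$ be the open orbifold $X_K(\mathbb C)$, with its area as volume.

Let $\gamma\ne1$ lie in a stabilizer, and lift it to $u\in B^\times$. Then $E=F(u)$ is a CM field, and $\zeta=u/\bar u$ is a root of unity of the same order as $\gamma$. This order is $O(n^2)$. Stabilizers are finite subgroups of $\mathrm{SO}(3)$, so they too have order $O(n^2)$. Put
$$\delta=(u-\bar u)^2/u\bar u=\zeta+\zeta^{-1}-2,\qquad\text{so that }|\mathrm N\delta|\le4^n .$$

Let $\eta$ and $\mathfrak d$ be the character and discriminant of $E/F$, and put $\Lambda(s)=(d\,\mathrm N\mathfrak d)^{s/2}\Gamma_{\mathbb R}(s+1)^nL(s,\eta)$. By the Hadamard product, $\Lambda$ has nonnegative Taylor coefficients at $s=1$. So $\lambda(\gamma):=\Lambda'(1)/\Lambda(1)$ is nonnegative, and
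$$1+\lambda(\gamma)\le\kappa^{-1}\Lambda(1+\kappa)/\Lambda(1)\qquad(0<\kappa<1).\tag{3.1}$$

**Proposition 3.1.** *For each $P\in\Omega$ with nontrivial stabilizer, choose $\gamma_P\neq1$ in that stabilizer. Then*
$$\sum_P\big(1+\lambda(\gamma_P)\big)\ll Q^{-c}\,\mathrm{vol}\,\Omega.$$

*Proof.* Fix $\gamma$ and put $T=E^\times/F^\times$. Let $i_v=1,\ q-1,\ q+1$ for $v\notin S$, $v\mid\mathfrak D$, $v\mid\mathfrak N$ respectively.

By Eichler's formula, the volume at level $K^0$ is an absolute constant times $\zeta_F(2)d^{3/2}(2\pi)^{-2n}\prod i_v$. Give the image of $\widehat O_E^\times$ volume one. By the class number formula, $T(F)\backslash T(\mathbb A_f)$ has volume $2(2\pi)^{-n}(d\,\mathrm N\mathfrak d)^{1/2}L(1,\eta)$.

Count the points whose stabilizer contains a conjugate of $\gamma$, with weights $|\mathrm{Stab}|^{-1}$. By unfolding, their total weight is $\ll\rho(\gamma)\,\mathrm{vol}\,\Omega$, where
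$$\rho(\gamma)=\frac{(2\pi)^n\,\mathrm N\mathfrak d^{1/2}L(1,\eta)}{d\,\zeta_F(2)}\prod_v\frac{o_v}{i_v},\qquad o_v=\sum_{\substack{x\in T_v\backslash G_v/K_v^0\\ \gamma\in xK_vx^{-1}}}\big[O_{E,v}^\times:(E_v\cap xO_vx^{-1})^\times\big].$$

*Local bound.* We claim that
$$L_v(1,\eta)\,|\mathfrak d|_v^{-1/2}\,\frac{o_v}{i_v}\le\zeta_v(1)\,|\delta|_v^{-1/2}\cdot\begin{cases}1&v\notin S,\\ q^{-1/2}&v\in S.\end{cases}\tag{3.2}$$

Suppose first that $v(u\bar u)$ is even. Scale $u$ to be a unit at $v$. The order $O_{F,v}[u]$ has conductor exponent $a$, where $|\delta|_v^{-1}=|\mathfrak d|_v^{-1}q^{2a}$. The order of conductor exponent $j$ has unit index $w_j=q^j/L_v(1,\eta)$ for $j\ge1$, and $w_0=1$. Hence
$$L_v(1,\eta)\sum_{j\le a}w_j\le q^a\zeta_v(1).$$

- If $v\notin S$, then $T_v$ is transitive on the vertices of the tree of each conductor. So $o_v=\sum_{j\le a}w_j$.
- If $v\mid\mathfrak N$, we count fixed oriented edges. For each $1\le j\le a$ there are two orbits joining conductors $j-1$ and $j$, and there are at most two orbits within conductor $0$. So $o_v\le2\sum_{j\le a}w_j$.
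- If $v\mid\mathfrak D$, then $o_v=2$ when $E_v$ is unramified and $o_v=1$ when it is ramified. In both cases $L_v(1,\eta)o_v/i_v\le2\zeta_v(1)/(q+1)$.

Since $2/(q+1)\le q^{-1/2}$, this gives (3.2).

Suppose next that $v(u\bar u)$ is odd. As $u/\bar u$ is a unit, $E_v$ is ramified, and we may take $u$ to be a uniformizer. Then $|\mathfrak d|_v^{-1}=q|\delta|_v^{-1}$. Also $o_v=0$ for $v\notin S$ and $o_v=1$ for $v\in S$. Again (3.2) holds.

*Summation.* Moving an Euler factor between $1$ and $1+\kappa$ changes it by a factor of at most $q^\kappa$. Do this at the places dividing $\delta\mathfrak{DN}$, and use $L_v(1+\kappa,\eta)\le\zeta_v(1+\kappa)$ elsewhere. Then (3.1) and (3.2) give
$$\rho(\gamma)(1+\lambda(\gamma))\ll_\kappa Q^{O(\kappa)}\,\frac{(4\pi)^n\zeta_F(1+\kappa)}{d\,N^{1/2}\,\zeta_F(2)} .$$

There are $O(n^4)$ conjugacy classes with $\zeta\ne-1$. If $\zeta=-1$, the class is determined by $u\bar u\in F^\times/F^{\times2}$, which is totally positive and has even valuation outside $S$. This leaves at most $2^{n+|S|}h_F$ classes. By (2.5),
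$$\sum_\gamma\rho(\gamma)(1+\lambda(\gamma))\ll_\kappa Q^{-0.01+O(\kappa)}\Big[\Big(\frac{8\pi}7\Big)^nd^{-0.49}\,\frac{\zeta_F(1+\kappa)^2}{\zeta_F(2)}\prod_{v\in S}2q^{-0.49}\Big].$$

At most $n$ places have a given norm. So we can choose $y=y(\kappa)\geq 4$ such that the places with $q>y$ contribute at most $\kappa n$ to the logarithm of the bracket. By (2.4), that logarithm is at most
$$\Big(\log\frac{8\pi}7-0.49\cdot4.1+\kappa\Big)n+\sum_{q_v\le y}t(q_v)+O_\kappa(1),$$
where
$$t(q)=\log\frac{q+1}{q-1}+\max(0,\log2-0.49\log q)-0.49\,b(q).$$
One computes $\log(8\pi/7)-0.49\cdot 4.1<-0.73$, $t(2)<0.58$, $t(3)<0.02$ and $t(4)<0$. For $q\ge5$ we have $t(q)\le\frac2{q-1}-\frac{1.96\log q}{q+1}<0$.

So the bracket is bounded for a small fixed $\kappa$. Removing the weights $|\mathrm{Stab}|^{-1}$ costs only $O(n^2)$. ∎

## 4. The Hodge bundle

In §§4–8, $X=X_O$ and $Q$ is large. Let $D_{\rm ell}=\sum(1-1/e_P)P$, summed over the elliptic points $P$ of order $e_P$.

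If $B=M_2(\mathbb Q)$, then $X$ has a single cusp $\infty$, of width one, and $\{\mathrm{Im}\,z>1\}/\mathbb Z$ embeds in $X$. In that case put $D=D_{\rm ell}+\infty$. Otherwise put $D=D_{\rm ell}$.

The Hodge bundle is $L=\omega_X(D)$, of degree $\mathrm{area}(X)/2\pi$. By Proposition 3.1, $\deg L=(2+o(1))g$. In particular $g\to\infty$.

**Models.** Let $v\mid p$. Let $Y\to X$ be the Galois cover, with group $W$, given by a sufficiently deep principal congruence subgroup of $\widehat O^\times$ of level prime to $p$. Mark its cusps, if any. Then $L$ pulls back to the log canonical bundle $\omega_Y$.

The stable model $\mathcal Y$ above $v$ is regular over an unramified extension of $O_{F,v}$. Deligne–Rapoport, Carayol and Čerednik–Drinfeld describe it as follows [Ca, BZ].

- If $v\notin S$, it is smooth.
- If $v\mid\mathfrak N$, let $\mathcal Y'$ be the smooth model with the level at $v$ removed. The special fibre of $\mathcal Y$ has two components, crossing at the supersingular points. One maps isomorphically to the fibre of $\mathcal Y'$. The other, $C$, maps to it by Frobenius, with degree $q$.
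- If $v\mid\mathfrak D$, all components are rational and the dual graph is a quotient of the $(q+1)$-regular tree.

These descriptions are Hecke equivariant. For $v\in S$, let $B'$ be the definite algebra obtained from $B$ by changing the invariants at $v$ and at the split real place. Over all components of $X_K$ together, the $W$-orbits of nodes, with their stabilizers, form the space $\Omega$ of §3 for $B'$ and the same set $S$. For $v\mid\mathfrak D$, the orbits of irreducible components form the space $\Omega$ for $B'$ and $S\setminus\{v\}$.

**Metrics.** At finite places, give $L$ the metric descended from $\omega_{\mathcal Y}$. It does not depend on $Y$. At infinite places use $\|dz\|=2\,\mathrm{Im}\,z$. In the cusp case, replace this by $\|dz\|=4$ on $\{\mathrm{Im}\,z\ge2\}$. This defines a continuous semipositive adelic $\mathbb Q$-line bundle $\bar L$.

**Lemma 4.1.** *We have*
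$$\frac{n\,\bar L^2}{g}\ge4\log d-10n+\sum_{v\mid\mathfrak D}\frac{3q-1}{q-1}\log q+\sum_{v\mid\mathfrak N}\frac{3q+1}{q+1}\log q-o(\log Q).$$

*Proof.* Let $\bar L_0$ be the Hodge bundle at the level of a maximal order. Yuan [Y, Thm. 1.1] proves
$$\frac{n\,\bar L_0^2}{2\deg L_0}=-\frac{\zeta_F'}{\zeta_F}(-1)-\frac n2+\sum_{v\mid\mathfrak D}\frac{3q-1}{4(q-1)}\log q .$$
By the functional equation, the first two terms equal
$$\log d+\frac{\zeta_F'}{\zeta_F}(2)-\Big(\gamma_0+\log2\pi-\frac12\Big)n.$$
This is at least $\log d-2.5n$, because $\frac{\zeta_F'}{\zeta_F}(2)\ge n\frac{\zeta'}{\zeta}(2)>-0.57n$.

The ratio $\bar L^2/\deg L$ is invariant under pullback. On a common cover, $\bar L$ and $\bar L_0$ differ only above $\mathfrak N$ and near the cusps.

At $v\mid\mathfrak N$, inseparability gives $\omega_{\mathcal Y}=\pi^*\omega_{\mathcal Y'}+aC$ with an integer $a\ge1$. So the self-intersection increases by
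$$aC\cdot(\omega_{\mathcal Y}+\pi^*\omega_{\mathcal Y'})\ge\Big(\frac12+\frac q{q+1}\Big)\deg\omega_Y.$$
The truncation at the cusp decreases the norm and preserves semipositivity, so it also increases the self-intersection. ∎

Put $f_w=\log(\|\cdot\|_{\bar\omega,w}/\|\cdot\|_{\bar L,w})$, a Green function for $D$. Expanding $(\bar L-\bar\omega)(\bar L+\bar\omega)$ gives
$$\bar L^2-\bar\omega^2=h_{\bar L}(D)+h_{\bar\omega}(D)+\sum_wJ_w,\qquad J_w=\int f_w\,\big(c_1(\bar L)_w+c_1(\bar\omega)_w\big).\tag{4.1}$$

We will use the following non-archimedean **Schwarz lemma**. Let an analytic map from the open unit disc, with coordinate $z$, to a curve of genus at least two send $0$ to $x$. If a local parameter $t$ at $x$ pulls back to $az^e+\cdots$, then
$$\|dt\|\ge|a|\quad\text{for the metric of the stable model.}\tag{4.2}$$
Indeed, the image avoids the minimal skeleton [Be, §4.5]. So it lies in the component of the complement that contains $x$. That component is an open unit disc whose coordinate has differential of norm one.

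## 5. Heights of elliptic points

The formula of Yuan and Zhang for the height of a CM point excludes places ramified in both $E$ and $B$. Such places do occur for Atkin–Lehner fixed points, so we prove an upper bound valid in all cases.

**Proposition 5.1.** *Every elliptic point $P$ satisfies $h_{\bar L}(P)\le\lambda(\gamma_P)/n+(\log Q)^{O(1)}$.*

*Proof.* Let $E\subset B$ be the field of $P$ and put $\mathcal O=E\cap O$. By the local analysis in §3, the conductor of $\mathcal O$ divides $\delta$. Minkowski's theorem gives a nonzero $\theta=-\bar\theta\in\mathcal O$ with $\log|\mathrm N\theta|\le(\log Q)^{O(1)}$.

*A moduli interpretation.* View $B=E\oplus Ej$ as a hermitian $E$-space under the reduced norm. Its special unitary group is $B^1$, acting on the right. The lattice $O$ and the alternating form $\mathrm{Tr}_{F/\mathbb Q}\mathrm{Trd}(\theta x\bar y)$ define Shimura's family over $\mathbb H$ of polarized abelian varieties of dimension $2n$ with $\mathcal O$-action.

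A unitary automorphism of $O$ that is congruent to $1$ modulo $r\ge3$ has determinant $1$. So the quotient $Y_r$ of $\mathbb H$ by the principal congruence subgroup of level $r$ in $O^1$ is a component of the corresponding fine moduli space. For suitable $r$ prime to $p$, it maps to the curve $Y$ of §4.

The fibre $A$ over $P$ is isogenous to $A_1\times A_2$. Here the $A_i$ have CM by $O_E$, and their lattices are the $O_E$-spans of the projections of $O$ to $E$ and $Ej$. Their CM types $\Phi_1,\Phi_2$ differ in a single pair of embeddings, $\sigma_1\in\Phi_1$ and $\sigma_2=\bar\sigma_1\in\Phi_2$.

The two projections preserve $O$ after multiplication by the discriminant of $\mathcal O$. So there is an even integer $m$, with $\log m\le(\log Q)^{O(1)}$, that is divisible by this discriminant and kills the kernels of the isogeny and of the polarization.

Work over a number field where these varieties have good reduction. Let $\omega_i$ be the $\sigma_i$-eigenline in $H^0(A,\Omega^1)$. Give it the integral structure from the abelian scheme and the Hodge metric of the polarization. The Kodaira–Spencer map $\alpha\otimes\beta\mapsto\langle\nabla\alpha,\beta\rangle$ identifies $\omega_1\otimes\omega_2$ with $L|_P$.

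Yuan and Zhang define $h(\Phi_i,\sigma_i)$ as half the degree of the tensor product of the corresponding eigenlines for $A_i$ and its dual. The isogeny, the polarization and the idempotents of $E$ have denominators dividing $m^{O(1)}$. Hence $\widehat{\deg}\,\omega_i=h(\Phi_i,\sigma_i)+O(\log m)$.

The averaged Colmez formula, in its form for nearby CM types [YZ, Thm. 1.1 and §§1.2, 2], reads
$$h(\Phi_1,\sigma_1)+h(\Phi_2,\sigma_2)=\frac1n\Big(-\frac{L'}{L}(0,\eta)-\frac12\log\mathrm N\mathfrak d\Big).$$
By the functional equation this is $\lambda(\gamma_P)/n+O(\log Q)$.

At infinite places the Kodaira–Spencer map is an isometry up to an absolute constant, since both metrics are $\mathrm U(1,1)$-invariant. It remains to prove the following at each finite $w\mid p$, for unit vectors $\alpha\in\omega_1$ and $\beta\in\omega_2$:
$$\|\alpha\otimes\beta\|_{\bar L,w}\ge|m|_w^{O(1)}.\tag{5.1}$$

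*Case $p\nmid m$.* The moduli space is smooth at $w$, and Kodaira–Spencer is an integral isomorphism. The residue disc of $A$ maps to $Y$, so (4.2) gives (5.1).

*Case $p\mid m$.* Let $H=H^1_{\rm dR}(A/O_w)$. Choose unit vectors $\alpha'$ in the $\sigma_2$-eigenline of $H^1_{\rm dR}(A_1)$ and $\beta'$ in the $\sigma_1$-eigenline of $H^1_{\rm dR}(A_2)$. Both $\langle\alpha,\alpha'\rangle$ and $\langle\beta,\beta'\rangle$ have absolute value at least $|m|_w^{O(1)}$. Put
$$\nu(x)=m^C\big(\langle x,\alpha'\rangle\beta'+\langle x,\beta'\rangle\alpha'\big).$$
This operator commutes with $E$, lies in the symplectic Lie algebra, and has $\nu^2=0$. For a large absolute constant $C$ it maps $H$ into $p^2H$.

Consider the filtration $(1+z\nu)\mathrm{Fil}^1$ on $H\otimes O_w[[z]]$. It is $\mathcal O$-stable, isotropic, and constant modulo $p^2$. By Serre–Tate and Grothendieck–Messing theory [Me], it defines a deformation of $A$, with its $\mathcal O$-action and polarization, over $O_w[[z]]$.

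This gives a map from the open unit disc to $Y$. At $z=0$ it pulls $\alpha\otimes\beta$ back to $\langle\nu\alpha,\beta\rangle\,dz$, and $|\langle\nu\alpha,\beta\rangle|\ge|m|_w^{O(1)}$. Now (4.2) gives (5.1). ∎

## 6. Finite places

Put
$$a_v=\frac{2(q-1)}{q+1}\quad(v\mid\mathfrak N),\qquad a_v=\frac{2(q+1)}{q-1}+\frac{6q}{q^2-1}\quad(v\mid\mathfrak D).$$

**Proposition 6.1.** $\displaystyle\ \frac ng\sum_{w\nmid\infty}(\varepsilon_w+\varphi_w+J_w)\le\sum_{v\in S}a_v\log q+o(\log Q)$.

*Proof.* If $v\notin S$, then $\mathcal Y/W$ is smooth and $W$ acts faithfully on the special fibre of $\mathcal Y$. So all three terms vanish.

Let $v\in S$, and fix a component of $X_K\otimes\overline F_v$. Subdivide the edges of the dual graph of $\mathcal Y$ that $W$ inverts. The quotient by $W$ is then a semistable model of $X$, and an edge with stabilizer of order $m$ has its length multiplied by $m$ [Li, Prop. 10.3.48]. Inverted edges give pendant edges, which we discard. Call the remaining graph $\mathcal G$. It contains the stable graph and retracts onto it.

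Call an orbit of edges *special* if its stabilizer is nontrivial. For $v\mid\mathfrak D$, use the same word for vertices. Let $s-1$ be the number of special orbits plus the number of elliptic points.

By Proposition 3.1 and §4, the average of $s-1$ over the components is $O(gQ^{-c})$. For vertices, the bound obtained is $(g/q)(Q/q)^{-c}\le gQ^{-c}$. In view of (2.6), it suffices to prove, for each fixed $\kappa>0$,
$$\varepsilon_w+\varphi_w+J_w\le(a_v+\kappa)g+O_\kappa(n^{O(1)}s).\tag{6.1}$$

*Total length.* Computing $\deg\omega_Y$ on the special fibre shows that $\sum1/m$, taken over edge orbits, equals $\frac{q-1}{q+1}\cdot\frac{\deg L}2$ for $v\mid\mathfrak N$. For $v\mid\mathfrak D$ it equals $\frac{q+1}{q-1}\cdot\frac{\deg L}2$. Since $\deg L=2g+O(s)$, we get, in the two cases,
$$\ell\le\Big(\frac{q-1}{q+1}\Big)^{\pm1}g+O(n^2s).\tag{6.2}$$

*The term $\Theta$ for $v\mid\mathfrak N$.* Either $\mathcal G$ has one vertex, or it has two vertices joined by $\gg g$ edges of length $O(n^2)$. In both cases $\Theta/g\ll n^2$, and all vertices lie on the stable graph.

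*The term $\Theta$ for $v\mid\mathfrak D$.* Let $m_x$ be the order of the stabilizer of a vertex $x$, and let $s_x$ be the number of special oriented edges leaving $x$. The measure $c_1(\bar L)$ has mass $\mu_L(x)=(q-1)/m_x$ at $x$. The valence of $x$ is at most $(q+1)/m_x+s_x$, so
$$\mu_\omega(x)\le\mu_L(x)+s_x.\tag{6.3}$$

With vertex weights $1/m_x$, the Laplacian of $\mathcal G$ is $q+1-T_v$, where $T_v$ is the Hecke operator. By Jacquet–Langlands and the Ramanujan bound [Bl], the eigenvalues $\lambda$ of $T_v$ lie in $[-2\sqrt q,2\sqrt q]$. The only exceptions are the simple eigenvalue $q+1$ and possibly the simple eigenvalue $-(q+1)$. Hence
$$r(x,y)\le\frac{m_x+m_y}{(\sqrt q-1)^2}\ll n^2.$$
By (6.3) and the spectral expansion of $r$,
$$\Theta\le\sum_{x,y}\mu_L(x)\mu_L(y)r(x,y)+O(n^2sg)=2(q-1)\deg L\sum_{\lambda\ne q+1}\frac1{q+1-\lambda}+O(n^2sg).$$
There are $\deg L/(q-1)+O(s)$ eigenvalues. So in all cases $\Theta/g\ll g/q+n^2s$.

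Now fix $q$, and consider a sequence of such graphs with $s/g\to0$. Delete the special vertices and restore $(q+1)$-regularity by adding half-loops. By interlacing, this changes the number of eigenvalues in any interval by $O_q(s)$.

The resulting graphs are weakly Ramanujan: a proportion tending to $1$ of their eigenvalues lies in $[-2\sqrt q,2\sqrt q]$. By [AGV, Thm. 4], such graphs converge locally to the regular tree. So the average of $1/(q+1-\lambda)$ tends to the diagonal Green function of the tree, which is $q/(q^2-1)$.

Use this limit when $q$ is bounded and $s/g$ is small, and use $\Theta/g\ll g/q+n^2s$ otherwise. We obtain, uniformly in $q$,
$$\frac{3\Theta}{4g}\le\Big(\frac{6q}{q^2-1}+\kappa\Big)g+O_\kappa(n^2s).\tag{6.4}$$

*The term $J_w$.* Both measures in $J_w$ are supported on vertices of $\mathcal G$. At a vertex $x$, the value $f_w(x)$ is a sum of two terms. One is the valuation of the different of $\mathcal Y\to\mathcal Y/W$ along the component. The other is the distance from $x$ to the stable graph.

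The special fibres are reduced, so the different divides the order of the inertia group (consider the trace of $1$). Its valuation is therefore $O(n^2)$. If inertia is nontrivial at $x$, then every edge at $x$ is special. So such vertices have total mass $O(s)$ for both measures.

The distance term occurs only for $v\mid\mathfrak D$. It is the resistance between two vertices, so it is $O(n^2)$. By (6.3) and $\deg L=2g+O(s)$, the vertices off the stable graph have $\mu_L$-mass $O(s)$.

Thus $J_w\ll n^2s$. Together with (2.3), (6.2) and the bounds for $\Theta$, this proves (6.1). ∎

## 7. Infinite places

**Proposition 7.1.** *The following hold at every infinite place $w$.*

1. *$\varphi_w+J_w\le(1+o(1))g$.*
2. *Let $P$ be elliptic of order $e$, and let $z$ be a unit-disc coordinate on $\mathbb H$ centred above $P$. Then $t=z^e$ satisfies $\log\|dt\|_{\rm Ar}(P)\ge-O(n^2)$.*
3. *At a cusp, $t=e^{2\pi iz}$ satisfies $\log\|dt\|_{\rm Ar}(\infty)\ge-O(1)$.*

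*Proof.* Fix $R\ge1$. For $x\in X$ with lift $\tilde x$, put
$$M(x)=\#\{\gamma:d(\tilde x,\gamma\tilde x)\le2R+2\}.$$
Call $x$ *thin* if $M(x)>1$. The *core* is $X$ minus the cusp region $\{\mathrm{Im}\,z>2\}$, if there is one.

Elliptic orders are $O(n^2)$, and translation lengths are $\gg1/n$ by Dobrowolski's bound for the Mahler measure. So the Margulis lemma gives $M\ll_Rn^2$ within bounded distance of the core. In the cusp, $M\ll_R\mathrm{Im}\,z$.

Let $\mathcal K(x,y)$ be the Bergman kernel of holomorphic one-forms, measured against the area form $dA$. Put $\beta(x)=\mathcal K(x,x)$. Then
$$\int|\mathcal K(x,y)|^2dA(y)=\beta(x),\qquad |\mathcal K(x,y)|^2\le\beta(x)\beta(y),$$
and the Arakelov measure is $\mu=\beta\,dA/g$.

The mean value inequality gives $\beta\ll n^2$ on the core. In the cusp, the maximum principle gives $\beta\ll(\mathrm{Im}\,z)^2e^{-4\pi\mathrm{Im}\,z}$. By (2.6),
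$$\int M\beta\,dA=(1+o(1))g,\qquad\int M\,c_1(\bar L)=(2+o(1))g.\tag{7.1}$$

*The Green function.* Let $\mathfrak g(x,y)\sim-\log|x-y|$ be the Arakelov Green function. Let $A(\rho)$ be the area of a hyperbolic disc of radius $\rho$. Define
$$k(\rho)=\int_\rho^R\Big(1-\frac{A(t)}{A(R)}\Big)\frac{dt}{\sinh t}\quad(\rho\le R),\qquad k(\rho)=0\quad(\rho>R).$$
For $\rho\le R$ we have $0\le k(\rho)\le\log\frac{\tanh(R/2)}{\tanh(\rho/2)}$. Also $k(\rho)+\log\tanh(\rho/2)$ is bounded near $0$, and $\int_{\mathbb H}k\,dA\ll R$.

Put $k_x(y)=\sum_\gamma k(d(\tilde x,\gamma\tilde y))$. This is a potential for $\delta_x-m_x$, where $m_x$ is the image in $X$ of the uniform probability measure on the $R$-ball about $\tilde x$. The density of $m_x$ is $\ll e^{-R}M(x)$.

Comparing Laplacians gives $\mathfrak g(x,y)=k_x(y)-\int k_x\,d\mu+\int\mathfrak g(\cdot,y)\,dm_x$. Applying this in both variables,
$$\mathfrak g(x,y)=k_x(y)+\int k_y\,dm_x-\int(k_x+k_y)\,d\mu+\iint\mathfrak g\,d(m_x-\mu)\,d(m_y-\mu).$$
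Since $\lambda_1\ge3/16$, the last term is $O(\|m_x-\mu\|_2\|m_y-\mu\|_2)$. Therefore, with an absolute implied constant,
$$\mathfrak g(x,y)=k_x(y)+O\big(Re^{-R}(M(x)+M(y))+Rn^2/g\big).\tag{7.2}$$

*The invariant $\varphi$.* By [Z10], $\varphi_w=2\iint\mathfrak g\,|\mathcal K|^2\,dA\,dA$. Expanding in a power series shows that every holomorphic $h$ satisfies
$$\int_{|z|<r}\log\frac r{|z|}\,|h|^2\le\frac12\int_{|z|<r}|h|^2$$
for Lebesgue measure. Hence $\int k_x(y)|\mathcal K(x,y)|^2dA(y)\le\beta(x)/2$ if $x$ is not thin. For thin $x$ this integral is $O(Rn^4)$. By (2.6), (7.1) and (7.2),
$$\varphi_w\le\big(1+O(Re^{-R})+o(1)\big)g.$$

*The integral $J_w$.* We have $f_w(x)=\lim_{y\to x}\big(\mathfrak g(x,y)+\log\tanh\frac{d(x,y)}2\big)$. By (7.2),
$$f_w(x)\le\sum_{\gamma\ne1}k(d(\tilde x,\gamma\tilde x))+O\big(Re^{-R}M(x)+Rn^2/g\big).$$
By (7.1), the error term contributes $(O(Re^{-R})+o(1))g$ to $J_w$.

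Consider the average of the sum over a unit ball near the core. It vanishes unless the centre of the ball is thin. If the centre is thin, there are $O_R(n^2)$ nonzero terms. Each has average $O_R(\log2n)$, by the bounds on rotation angles and translation lengths.

On the interior of the core, the measure $c_1(\bar L)+c_1(\bar\omega)$ has density $O(n^2)$. So by (2.6), the sum contributes $o(g)$ there. The cusp region and its boundary contribute $O_R(1)$. Letting $R\to\infty$ proves (1).

For (2), take $R=1$ in (7.2) and use $k_P(y)\ge e\,k(d(P,y))$.

For (3), the function $\log\|dt\|_{\rm Ar}$ is superharmonic on the cusp disc. By (7.2) it is at least $-O(1)$ on the boundary. ∎

## 8. Proof of Theorem B

Let $P$ be elliptic of order $e$. Taking the leading coefficient of $Y\to X$ gives a canonical isomorphism $\omega_X|_P\cong(L|_P)^{\otimes e}$.

At finite places, apply (4.2) to the maximal open disc of $Y$ about a point above $P$. At infinite places, apply Proposition 7.1(2). Together these give
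$$h_{\bar\omega}(P)\le e\,h_{\bar L}(P)+O(n^2).$$

At a cusp, $dt/t$ has $\bar L$-norm one at all finite places, so $h_{\bar L}(\infty)=O(1)$. The Tate curve maps the open unit $t$-disc to $X$ at every finite place. So (4.2) and Proposition 7.1(3) give $h_{\bar\omega}(\infty)\le O(1)$.

Propositions 3.1 and 5.1 now yield $h_{\bar L}(D)+h_{\bar\omega}(D)\le o(g)$. By (2.2) and (4.1),
$$\langle\Delta_\xi,\Delta_\xi\rangle\ge\bar L^2-\sum_{w\nmid\infty}(\varepsilon_w+\varphi_w+J_w)-\sum_{w\mid\infty}(\varphi_w+J_w)-o(g).$$
Inserting Lemma 4.1 and Propositions 6.1 and 7.1, we get
$$\frac ng\langle\Delta_\xi,\Delta_\xi\rangle\ge4\log d-11n+\log N-\sum_{v\mid\mathfrak D}\frac{8q+2}{q^2-1}\log q-o(\log Q).$$

For $q\ge17$ we have $\frac{8q+2}{q^2-1}<\frac12$. For all $q$ we have $\frac{8q+2}{q^2-1}\log q\le3.5\,b(q)$. This is checked directly for $q=2$, and follows from $8q+2\le14(q-1)$ for $q\ge3$.

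Apply (2.4) with $y=16$ to $3.5\log d$. Since $3.5\cdot4.1>11$, the right side is at least $\frac12\log d+\frac12\log N-o(\log Q)$. ∎

## 9. Proof of Theorem A

If $X_\Gamma$ is critical and $\Gamma\subset\Gamma_O$, then $X_O$ is critical. By Theorem B, only finitely many $\Gamma_O$ occur.

So fix $\Gamma_0=\Gamma_O$, and suppose it has infinitely many critical congruence subgroups $\Gamma_i$. Their indices tend to infinity. We may pass to subsequences, and we may enlarge the $\Gamma_i$. From now on, constants may depend on $\Gamma_0$ and other fixed choices, but not on $i$.

### 9.1. Reduction to prime-power level

Let $U_i\subset\prod_pO_p^1$ be the closure of the preimage of $\Gamma_i$ in $O^1$. By strong approximation, its index tends to infinity. After passing to a subsequence, one of the following holds.

- **(I)** There are primes $p=p_i\to\infty$ such that $U_i$ does not surject onto $\prod_{v\mid p}\mathrm{PSL}_2(\mathbb F_v)$.
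- **(II)** For a fixed $p$, the index of the image of $U_i$ in $O_p^1$ tends to infinity.

Indeed, suppose (I) fails. Then for all $p>p_0$, every $U_i$ surjects onto $O_p^1$, by the lifting lemma of Serre and Ribet [Ri, Thm. 2.1]. The simple quotients of $O_p^1$ do not occur in the other factors, so Goursat's lemma gives $U_i\supset O_p^1$. The group $\prod_{p\le p_0}O^1_p$ has an open subgroup that is a product of pro-$p$ groups for distinct $p$. Closed subgroups of such a product are themselves products, so (II) follows.

Let $\bar G$ be the closure of $\Gamma_0$ in $\prod_{v\mid p}K_v$. Consider the following algebraic subgroups $M$ of $\mathrm{PGL}_2^n$:

- **(a)** the preimage of a finite subgroup of one factor;
- **(b)** the preimage of the normalizer of a torus in one factor;
- **(c)** the preimage of a conjugate of the diagonal in two factors;
- **(d)** the preimage of a Borel subgroup of one factor.

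*Case (I).* Since $\Gamma_0$ is abelian modulo the image of $O^1$, the image of $\Gamma_i$ in $\prod\mathrm{PGL}_2(\mathbb F_v)$ does not contain $\prod\mathrm{PSL}_2(\mathbb F_v)$. Apply Dickson's classification and Goursat's lemma. There are two possibilities.

- The image lies in a Borel subgroup over some $\mathbb F_v$.
- Over $\overline{\mathbb F}_p$ it lies in a group $M$ of type (b), of type (c), or of type (a) with finite group of order at most $60$. Subfield subgroups fall under (c).

In the first case, $\Gamma_i$ normalizes an Eichler order of level $\mathfrak Nv$. Theorem B excludes this for large $p$. Let $H\subset\bar G$ be the preimage of the image of $\Gamma_i$ modulo $p$, and put $k=1$.

*Case (II).* Let $\bar G(k)$ be the kernel of the conjugation action on $O/p^kO$. By a diagonal argument, the images of $\Gamma_i$ in each $\bar G/\bar G(k)$ stabilize. They define a closed subgroup $H_\infty$. It is not open, because open pro-$p$ subgroups of $\bar G$ have open Frattini subgroup.

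So $\mathrm{Lie}(H_\infty)\otimes\overline{\mathbb Q}_p$ is a proper subalgebra of $\mathfrak{sl}_2^n$, normalized by $H_\infty$. Either one of its projections is proper, or its projection to some two factors is a graph. Hence $H_\infty$ lies in a fixed $M$ of one of the types (a)–(d).

In type (d) we may assume that the Borel subgroup is defined over $F_v$, since otherwise $H_\infty$ lies in a group of type (b). Put $H=H_\infty\bar G(k)$ with $k\to\infty$.

In both cases, let $\Gamma$ be the preimage of $H$ in $\Gamma_0$. Then $X=X_\Gamma$ is critical, and it is a component of $X_{K^pH}$. The index $I=[\Gamma_0:\Gamma]$ tends to infinity, and $I\le p^{O(k)}$. The gonality of $X$ is $\gg I$.

### 9.2. Fixed points are sparse

Choose an elliptic element $\alpha\in B^1$ whose image is not in $\Gamma_0$. In case (II), require also that $\alpha\in O_p^1$.

In type (d), use weak approximation to take $\alpha$ close at $p$ to a regular split element of $M$. After conjugating $H_\infty$ and $M$ by an element of $\bar G$, we then have $\alpha\in M$. This conjugation does not change the curves.

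**Lemma 9.1.** *There is $\delta_0>0$ such that, for each fixed $\gamma\in G(F)\setminus\{1\}$ and each $a\in\{1,\alpha\}$, the set $\{x\in\bar G:x\gamma x^{-1}\in HaH\}$ has Haar probability $O_\gamma(I^{-\delta_0})$.*

*Proof.* We first find a regular function $\phi$ on $\mathrm{PGL}_2^n$, of bounded degree, that vanishes on $MaM$ but not on the conjugacy class of $\gamma$. All components of $\gamma$ are nontrivial, and remain so modulo large $p$.

- In type (a), $MaM$ is finite in one factor, while the class of $\gamma$ is not.
- In type (b), after conjugation, $y_{11}y_{12}y_{21}y_{22}/(\det y)^2$ is bi-invariant under $M$. It vanishes on triangular members of the class, but not on generic ones. Subtract its value at $a$.
- In type (c), after conjugation, use $\mathrm{tr}(y_1y_2^{-1})^2/\det(y_1y_2^{-1})$ in the same way. It is nonconstant on the class, because the conjugates of a nonscalar matrix affinely span the matrices of the same trace.
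- In type (d), $MaM=M$, and we use $y_{21}^2/\det y$.

After clearing denominators, $\phi(x\gamma x^{-1})$ is a nonzero polynomial in $x\in O\otimes\mathbb Z_p$. Its degree is bounded independently of $\gamma$. In case (I), it vanishes modulo $p$ with probability $O(1/p)$.

In case (II), it has absolute value $O(p^{-k})$ on the set in question. The set where a fixed nonzero polynomial is that small has measure $O(p^{-ck})$, where $c>0$ depends only on the degree and the number of variables. Since $I\le p^{O(k)}$, the lemma follows. ∎

For a divisor $D$, let $\|D\|$ be the sum of the absolute values of its coefficients. Let $\mathrm{Fix}^\circ$ denote the non-cuspidal part of $\mathrm{Fix}$.

Fix two distinct primes $\mathfrak q,\mathfrak q'\nmid pN$ of large residue characteristic. For $j\ge1$, let $T_j$ be the Hecke operator that sums over the vertices at distance $2j$ in the tree at $\mathfrak q$. Define $T'_j$ likewise at $\mathfrak q'$. These operators preserve $X$, are symmetric, and commute. Let $Z_\alpha$ be the correspondence $\Gamma\alpha\Gamma$.

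For fixed $j$, each of the divisors
$$D_{\rm ell},\qquad\mathrm{Fix}^\circ(T_j),\qquad\mathrm{Fix}^\circ(T_j'),\qquad\mathrm{Fix}^\circ(Z_\alpha)\tag{9.1}$$
on $X$ lies above a fixed finite set of CM points of $X_O$. Each has bounded multiplicities, because it is dominated by the pullback of the analogous divisor on $X_O$.

A point of the support has the form $\Gamma xz$, with $x\in\Gamma_0$ and $x\gamma x^{-1}\in HaH$. Here $(z,\gamma)$ runs over a fixed finite set of pairs with $\gamma z=z$ and $\gamma\neq1$. We have $a=\alpha$ for the last divisor and $a=1$ for the others. By Lemma 9.1, every divisor in (9.1) has norm $O(I^{1-\delta_0})$.

### 9.3. Sparse CM divisors are not torsion

Let $\mathfrak l\nmid pN$ be a prime. The *$\mathfrak l$-conductor* of a CM point is the conductor exponent of its order at $\mathfrak l$. In the tree at $\mathfrak l$, it is the distance from the corresponding vertex to the set of vertices of conductor zero. That set is a vertex, an edge or a line. Hecke operators at other primes preserve the $\mathfrak l$-conductor.

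**Lemma 9.2.** *Let $D\ne0$ be supported on CM points, with largest $\mathfrak l$-conductor $m$. Let $T\neq0$ be a linear combination of distance operators at $\mathfrak l$, with largest distance $r$. Then $TD$ contains a point of $\mathfrak l$-conductor $m+r$.*

*Proof.* Pull $D$ back to a function on the tree through a point $x$ of its support with conductor $m$. Take $y$ at distance $r$ from $x$, with conductor $m+r$. Then $x$ is the only vertex of conductor at most $m$ within distance $r$ of $y$. So $TD$ is nonzero at $y$. ∎

Put $\mathcal V=\mathrm{Pic}(X)_{\mathbb Q}/\mathbb QL$. Our correspondences multiply $L$ by their degree, so they act on $\mathcal V$. Cusps vanish in $\mathcal V$ by the Manin–Drinfeld theorem. Hence
$$\xi=-D_{\rm ell}/(2g-2)\quad\text{in }\mathcal V.\tag{9.2}$$

The next lemma combines the Eichler–Shimura relation with gonality, a device familiar from the study of torsion on modular Jacobians.

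**Lemma 9.3.** *Let $D$ be an integral divisor on $X$ lying above a fixed finite set of CM points of $X_O$. Suppose that $\|D\|=o(I)$ and that $D=0$ in $\mathcal V$. Then $D=0$ once $I$ is large.*

*Proof.* Fix an odd prime $l\nmid pN$ that splits completely in the CM fields of these points and is prime to their conductors. Let $\mathfrak l\mid l$, and let $\mathrm{Fr}$ be a Frobenius element at $\mathfrak l$. By Shimura reciprocity, the points of $D$ are defined over an unramified extension of $\mathbb Q_l$, and $\mathrm{Fr}$ preserves their conductors.

The curve $X_{K^pH}$ has good reduction at $\mathfrak l$. By the Eichler–Shimura relation [Ca], the divisor
$$D'=T_{\mathfrak l}D-\mathrm{Fr}\,D-l\,\mathrm{Fr}^{-1}D$$
lies on one component and reduces to zero. In particular it has degree zero. Its class is a rational multiple of $L$, so it is torsion.

Reduction is injective on torsion over unramified extensions of $\mathbb Q_l$ when $l>2$. Hence $D'$ is principal. But $\|D'\|=o(I)$ is less than the gonality, so $D'=0$.

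If $D\ne0$, then $T_{\mathfrak l}D$ contains a point of $\mathfrak l$-conductor $1$, by Lemma 9.2. The other two terms of $D'$ contain no such point. So $D=0$. ∎

### 9.4. The contradiction

Fix an integer $r\ge2$ with $2/(r-1)<\delta_0$. The integers $c(T_j)$ and $c(T'_j)$ of (2.1), for $j\le r$, are $O(I)$. By the pigeonhole principle there are nonzero integral combinations
$$T=\sum_{j\le r}x_jT_j,\qquad T'=\sum_{j\le r}x_j'T_j',\qquad |x_j|,|x_j'|\ll I^{1/(r-1)},$$
with $c(T)=c(T')=0$.

Put $\Phi=\mathrm{Fix}^\circ(T)$ and $\Phi'=\mathrm{Fix}^\circ(T')$. Since $X$ is critical, (2.1) gives $\Phi=2T\xi$ and $\Phi'=2T'\xi$ in $\mathcal V$. So $T'\Phi-T\Phi'$ vanishes in $\mathcal V$. Its norm is $O(I^{1-\delta_0+2/(r-1)})=o(I)$. By Lemma 9.3,
$$T'\Phi=T\Phi'\quad\text{as divisors.}\tag{9.3}$$

We claim that a non-cuspidal fixed point of $T_j'$ has $\mathfrak q'$-conductor at most $j$. Such a point is fixed by some $\gamma\in G(F)$ that lies in $K$ away from $\mathfrak q'$ and moves the base vertex at $\mathfrak q'$ by $2j$. There are two cases.

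- If $\gamma$ is hyperbolic on the tree, its axis is the set of vertices of conductor zero.
- Otherwise $\gamma$ has finite order. Since $\mathfrak q'$ has large residue characteristic, the number $\delta$ of §3 is a unit there. So the fixed set of $\gamma$ is the set of vertices of conductor zero.

In both cases the displacement is at least twice the conductor. This proves the claim.

Let $j$ be the largest index with $x'_j\ne0$. All points of $T\Phi'$ have $\mathfrak q'$-conductor at most $j$. If $\Phi\neq0$, then by Lemma 9.2, $T'\Phi$ contains a point of conductor at least $2j$. So (9.3) forces $\Phi=0$.

Therefore $T\xi=0$ in $\mathcal V$, and by (9.2), $TD_{\rm ell}=0$ in $\mathcal V$. After clearing a bounded denominator, Lemma 9.3 gives $TD_{\rm ell}=0$ as a divisor. Lemma 9.2 then gives $D_{\rm ell}=0$. Thus $\xi=0$ in $\mathcal V$.

Now (2.1) shows that $\mathrm{Fix}^\circ(Z_\alpha)=0$ in $\mathcal V$. By Lemma 9.3 it is the zero divisor. But it is effective, and it contains the image of the fixed point of $\alpha$ in $\mathbb H$. This contradiction proves Theorem A. ∎
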